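# On the Gap to Capacity of Codes on Graphs under Iterative Decoding

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study ensembles of low-density parity-check (LDPC) codes and generalized LDPC codes on random graphs, with arbitrary degrees of the code's coordinates. On the erasure channel, iterative decoding of such codes reaches capacity with parity checks of a single weight, and numerical optimization has long suggested that other channels behave in the same way. We prove that they do not. On every binary-input symmetric channel except the erasure channel, the rates achievable by belief propagation with checks of equal or nearly equal weight are bounded away from capacity. For arbitrary degree distributions, a gap $\varepsilon$ to capacity requires checks of weight at least $\varepsilon^{-1/3+o(1)}$, whereas earlier lower bounds were logarithmic in $1/\varepsilon$. For generalized LDPC codes, the local code must have a number of parity checks polynomial in $1/\varepsilon$, whatever its length, and a polynomial number suffices.

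## I. Introduction

The number of errors that a code on a sparse graph can correct by iterative decoding has been studied in two settings. In the first, every error pattern up to a given weight must be corrected. Zyablov and Pinsker [2] proved that Gallager's LDPC codes [1] correct a positive proportion of errors in this sense. Barg and Mazumdar [4] proved the same for Tanner's generalized LDPC codes [3] on random graphs and hypergraphs, with local codes of small distance. In the second setting only typical patterns must be corrected, and the benchmark is the capacity $C$ of the channel. This paper gives an upper bound that holds even in the second setting, for every choice of the degrees of the code's coordinates.

On the binary erasure channel (BEC), suitable degree distributions bring the rate $R$ arbitrarily close to $C$ [5]. Shokrollahi [6] achieved a gap $\varepsilon=C-R$ with all checks of the same weight $O(\log(1/\varepsilon))$. For other channels the distributions are found numerically [7]. Chung, Forney, Richardson and Urbanke [8] used checks of two consecutive weights and came within 0.0045 dB of the Shannon limit of the Gaussian channel. Their results suggested that the gap tends to zero as the degrees of the coordinates grow. The problem of extending the erasure result to other channels is singled out in the surveys [9], [10].

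The known upper bounds on the rate do not decide this question. The bounds of Gallager [1], Burshtein et al. [11], and Sason and Urbanke [12] apply to maximum-likelihood decoding, and give a gap that is exponentially small in the weight of the checks. Liu and Urbanke [13] showed that the classical sequences designed for the BEC fail on other channels. This does not cover sequences designed for the channel at hand.

In the first part of the paper we consider LDPC codes on any binary-input memoryless symmetric (BMS) channel that is not a BEC. Let $K\ge1$ be the mean square of the check weights divided by the square of their mean. We show that successful decoding by belief propagation implies
$$
C-R\ \ge\ \frac{\kappa}{K^3\ln^9(2K)},
$$
where $\kappa>0$ depends only on the channel. Thus ensembles of the kind used in [6] and [8] can approach capacity only on the BEC. In every sequence that approaches capacity on another channel, the largest check weight grows at least polynomially in $1/\varepsilon$, and the proportion of coordinates of degree two tends to zero. Spatially coupled codes reach capacity with checks of essentially one weight [14], so coupling achieves something that no choice of coordinate degrees can.

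In the second part we allow an arbitrary local code with $r$ parity checks, which covers the ensembles of [4]. We prove that $C-R\ge\kappa r^{-O(1)}$, and that a polynomial dependence on $r$ is the correct one.

The proof compares two estimates. An area inequality shows that close to capacity every iteration makes little progress. It rests on the potential function of [15] and is related to the area theorems of [16], [17]. The second estimate shows that near the end of decoding some iteration makes substantial progress. At that stage the unreliable messages evolve like a random walk of log-likelihood ratios, confined to a window whose width $\Lambda$ is logarithmic in the error rate. Confinement improves the contraction given by the stability condition of [7] by a term of order $\Lambda^{-2}$, and coordinates of higher degree cannot offset this term. The BEC is the only channel for which the walk does not move. Corrections of this form were discovered for travelling fronts by Brunet and Derrida [18], and they also occur in the planted matching problem [19].

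## II. Code ensembles

The $N$ coordinates of the code form one part of a bipartite graph. A proportion $L_i$ of them have degree $i$, where $i\ge2$ and finitely many $L_i$ are nonzero. Put
$$
l=\sum_i iL_i,\qquad \lambda_i=iL_i/l .
$$
Each vertex of degree $n$ in the other part carries a binary linear code of length $n$, called the local code. A vector is a codeword if its projection on the neighborhood of every such vertex lies in the local code. The $lN$ edges are placed by a uniformly random permutation. We assume that local codes have distance at least 2 and no coordinate that is identically zero.

We consider two ensembles, and attach a parameter $K\ge1$ to each.

- In $\mathscr L(L,\Gamma)$ the local codes are single-parity-check codes, and a proportion $\Gamma_n$ of them have length $n\ge2$, with finitely many $\Gamma_n$ nonzero. This is the standard irregular LDPC ensemble. Put $K=\sum_n n^2\Gamma_n/(\sum_n n\Gamma_n)^2$.
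- In $\mathscr G(L,A)$ every local code is a given $[n,n-r]$ code $A$. Put $K=r$.

As usual, $R$ is the design rate, that is, one minus the number of parity checks per coordinate. Let $Dl$ be the average length of the local code at the end of a uniformly chosen edge. Counting edges gives, for both ensembles,
$$
D=\frac K{1-R}. \tag{1}
$$

*Remark.* The graph and hypergraph ensembles of [4] have the same computation trees as $\mathscr G(L,A)$ with all coordinates of the same degree. Our results therefore apply to them.

## III. Decoding algorithm

### A. Channels

A BMS channel is a mixture of binary symmetric channels (BSCs) whose crossover probability $p\in[0,1/2]$ is revealed to the receiver. We identify the channel with the law $x$ of its log-likelihood ratio $\ell$ given the input 0. The useless and the perfect channel are $\Delta_0$ and $\Delta_\infty$, and their mixtures are the BECs. With $h$ the binary entropy, define
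$$
e(x)=\mathbb E\,p,\quad H(x)=\mathbb E\,h(p),\quad B(x)=\mathbb E\,2\sqrt{p(1-p)},\quad
\mu_m(x)=\mathbb E\,[1-(1-2p)^{2m}] .
$$
We extend these functionals linearly to differences of channels.

The channel $x\circledast z$ observes one bit through both $x$ and $z$. The channel $x\boxplus z$ describes the sum of two independent bits observed through $x$ and $z$. We write $x\succeq x'$ if $x$ is a degraded version of $x'$. We use the following standard facts [20, Ch. 4], [15, Sec. II].

1. Mixing, $\circledast$ and $\boxplus$ preserve the order $\succeq$. Degradation does not decrease $\mathbb Ef(p)$ for any concave nondecreasing $f$.
2. $B$ is multiplicative under $\circledast$, and $1-\mu_m$ is multiplicative under $\boxplus$.
3. $H=\sum_{m\ge1}\gamma_m\mu_m$, where $\gamma_m=1/(2m(2m-1)\ln2)$.
4. $H(x\circledast z)+H(x\boxplus z)=H(x)+H(z)$.

The last three facts give
$$
H(x\circledast z)=\langle x,z\rangle:=\sum_{m\ge1}\gamma_m\mu_m(x)\mu_m(z). \tag{2}
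$$
If $x\succeq x'$ and $z\succeq z'$, every term of the series $\langle x-x',z-z'\rangle$ is nonnegative. The definitions and Jensen's inequality give
$$
B(x)^2\le\mu_1(x)\le\min\{B(x),4e(x)\}. \tag{3}
$$

### B. Belief propagation

Fix a full-rank parity-check matrix of a local code. Let $X$ be uniform on $\{0,1\}^n$, let $S$ be its syndrome, and let $Y$ be the result of sending every coordinate of $X$ through a channel $a$. The *extrinsic channel* of coordinate $i$ is $X_i\mapsto(S,Y_{\sim i})$, where $Y_{\sim i}$ omits $Y_i$. It describes the message that belief propagation sends from the local code to that coordinate.

Let $\rho[a]$ be the average of the extrinsic channels over the edges of the graph. Let $c$ be the transmission channel, so that $C=1-H(c)$, and put
$$
\lambda[b]=\sum_i\lambda_i\,c\circledast b^{\circledast(i-1)} .
$$
Both maps preserve $\succeq$, and $\rho$ fixes $\Delta_0$ and $\Delta_\infty$. Define
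$$
a_0=b_0=\Delta_0,\qquad a_{t+1}=\lambda[b_t],\qquad b_{t+1}=\rho[a_{t+1}],
$$
$$
P_t=\sum_iL_i\,e(c\circledast b_t^{\circledast i}),\qquad y_t=B(b_t).
$$
For fixed $t$ and $N\to\infty$, the proportion of wrong bits after $t$ iterations converges to $P_t$, and no symmetric message-passing decoder does better [20, Ch. 4].

By induction, $a_t\succeq a_{t+1}$ and $b_t\succeq b_{t+1}$. Hence the *residual error rate* $P=\lim_tP_t$ exists. Successful decoding in the usual sense means $P=0$.

We record two elementary bounds. If $y=B(b)\le1/2$, then
$$
l\,B(\lambda[b])\le\sum_i iL_iy^{i-1}\le\min\{2y,\ 2L_2y+3y^2\}, \tag{4}
$$
where $3y^2$ bounds the terms with $i\ge3$. Keeping only the coordinates of degree two and using (3), we also have
$$
P_t\ge\tfrac14L_2B(c)^2y_t^4 . \tag{5}
$$

**Lemma III.1.** *Suppose that exactly $j$ other columns of the local parity-check matrix equal column $i$. Then the extrinsic channel of coordinate $i$ is $a^{\boxplus j}\boxplus z$, where $B(z)\le(nB(a))^2$. For a single-parity-check code, $j=n-1$ and $z=\Delta_\infty$. In all cases the extrinsic channel is at least as good as $a^{\boxplus(n-1)}$.*

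*Proof.* Let $J$ be the set of the $j+1$ equal columns and let $U=\sum_{k\in J}X_k$. The syndrome depends on $X_J$ only through $U$. The bits $U$ and $X_k$, $k\in J\setminus\{i\}$, are independent and sum to $X_i$. This gives the decomposition, with $z$ the channel from $U$ to $S$ and the outputs outside $J$.

By subadditivity of the square root, $B(z)\le\sum_I B(a)^{|I|}$. Here $I$ runs over the sets of columns outside $J$ whose sum is column $i$. That column is nonzero and occurs only in $J$, so $|I|\ge2$. If $nB(a)\le1$, the sum is at most $\sum_{w\ge2}(nB(a))^w/w!\le(nB(a))^2$. Otherwise the bound is trivial.

For the last claim, keep only one bit of the syndrome that involves $X_i$. ∎

### C. An area inequality

For $a\succeq a'$ put $a(\theta)=(1-\theta)a+\theta a'$, and define $b(\theta)$ in the same way for $b\succeq b'$. Let
$$
\mathcal C(a,a')=l\int_0^1\langle a-a',\ \rho[a]-\rho[a(\theta)]\rangle\,d\theta,
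$$
$$
\mathcal V(b,b')=l\int_0^1\langle \lambda[b]-\lambda[b(\theta)],\ b-b'\rangle\,d\theta .
$$
In both integrands every term of the series (2) is nonnegative.

**Lemma III.2.** *Let $\varepsilon^*=C-R+h(P)$. Then $\varepsilon^*\ge0$, and*
$$
\mathcal C(a_t,a_{t+1})\le\varepsilon^*,\qquad \mathcal V(b_t,b_{t+1})\le\varepsilon^*\quad(t\ge0),\qquad
\limsup_{t\to\infty}\mathcal C(a_t,\Delta_\infty)\le\varepsilon^* .
$$

*Proof.* Let $V(b)=\sum_iL_iH(c\circledast b^{\circledast i})$. By (2), its derivative in a direction $\dot b$ is $l\langle\lambda[b],\dot b\rangle$.

Let $\Sigma(a)$ be the sum of the entropies $H(S|Y)$ over all local codes, divided by $N$. If the coordinates of a local code use different channels $x_1,\dots,x_n$, then $H(S|Y)$ is multilinear in them. If $z_i$ is the extrinsic channel of coordinate $i$, then
$$
H(S|Y)=H(S|X_i,Y_{\sim i})+I(X_i;S|Y)=H(S|X_i,Y_{\sim i})+H(x_i)-\langle x_i,z_i\rangle .
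$$
Neither $H(S|X_i,Y_{\sim i})$ nor $z_i$ depends on $x_i$. Hence the derivative of $\Sigma$ in a direction $\dot a$ is $l(H(\dot a)-\langle\dot a,\rho[a]\rangle)$.

It follows that the function
$$
\Phi(a,b)=V(b)-\Sigma(a)+l\,(H(a)-\langle a,b\rangle)
$$
has partial derivatives $l\langle\dot a,\rho[a]-b\rangle$ and $l\langle\lambda[b]-a,\dot b\rangle$. Moreover, $\Phi(\Delta_0,\Delta_0)=R-C$ and $\Phi(\Delta_\infty,b)=V(b)$. Integrate along the segments
$$
(a_0,b_0)\to(a_1,b_0)\to(a_1,b_1)\to\dots\to(a_T,b_T)\to(\Delta_\infty,b_T).
$$
The result is
$$
C-R+V(b_T)=\sum_{t<T}\big[\mathcal C(a_t,a_{t+1})+\mathcal V(b_t,b_{t+1})\big]+\mathcal C(a_T,\Delta_\infty).
$$
All terms on the right are nonnegative, and $V(b_T)\le h(P_T)$ by concavity of $h$. Let $T\to\infty$. ∎

## IV. Achievable rates for the ensemble $\mathscr L(L,\Gamma)$

We begin with a description of channels in which both operations of the decoder are easy to estimate. For a channel $x$, let $\tilde x(d\ell)=e^{-\ell/2}x(d\ell)$. This is an even measure on $\mathbb R$ of mass $B(x)$, and $\circledast$ corresponds to convolution of these measures. Define
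$$
F_x(s)=\int e^{-|s-\ell|/2}\,\tilde x(d\ell),\qquad E_x(s)=e^{|s|/2}F_x(s).
$$
Up to normalization, $F_x(s)$ is the Bayes error probability of $x$ for prior odds $e^s$.

**Lemma IV.1.**

*(a) We have $0\le F_x(s)\le\min\{e^{-|s|/2},B(x)\}$ and $\int F_x=4B(x)$. If $x\succeq x'$, then $F_x\ge F_{x'}$.*

*(b) $F_{x\circledast z}=\tilde x*F_z$.*

*(c) $1-(1-E_x)(1-E_z)\le E_{x\boxplus z}\le E_x+E_z$.*

*Proof.* For a BSC, $\tilde x$ has atoms of mass $\sqrt{p(1-p)}$ at $\pm\ln\frac{1-p}p$. Substituting and mixing, we obtain
$$
E_x(s)=\mathbb E\min\{1,qp\},\qquad q=1+e^{|s|}\ge2 .
$$
This gives $E_x\le1$. It also gives monotonicity, because the integrand is concave and nondecreasing in $p$. The rest of (a), and (b), follow from the definition.

For (c) it suffices to consider BSCs with parameters $p,p'$. They combine to $p''=p+p'-2pp'$, which satisfies $\max\{p,p'\}\le p''\le p+p'$. This proves the upper bound, and also the lower bound when $qp\ge1$ or $qp'\ge1$. In the remaining case use $qp''\ge qp+qp'-(qp)(qp')$. ∎

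From now on $c$ is not a BEC, so in particular $0<C<1$. Let $Z$ be a random variable with law $\tilde c/B(c)$. It is symmetric, and its variance $\sigma^2$ is finite because $\ell^2e^{-\ell/2}$ is bounded for $\ell\ge0$. The assumption on $c$ says exactly that $\sigma>0$.

For $\Lambda>0$ put
$$
\omega=\frac\pi{2\Lambda},\qquad\vartheta=\sigma^2\omega^2,\qquad
\Psi_\Lambda(x)=\frac14\int_{-\Lambda}^{\Lambda}F_x(s)\cos(\omega s)\,ds .
$$
Convolution with $c$ multiplies $B$ by $B(c)$. The next lemma shows that $\Psi_\Lambda$ is comparable to $B$, but is multiplied by a slightly smaller factor.

**Lemma IV.2.**

*(a) We have $\Psi_\Lambda(x)\le B(x)\le2\Psi_\Lambda(x)+e^{-\Lambda/3}$. If $x\succeq x'$, then $0\le\Psi_\Lambda(x)-\Psi_\Lambda(x')\le B(x)-B(x')$.*

*(b) $\Psi_\Lambda(c\circledast x)\ge B(c)(1-\vartheta/2)\Psi_\Lambda(x)$.*

*(c) If $\Lambda$ is large enough in terms of $c$, then*
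$$
\Psi_\Lambda(c\circledast x)\le B(c)(1-\vartheta/3)\Psi_\Lambda(x)+2e^{-\Lambda/2}.
$$

*Proof.* By Lemma IV.1(a), for every $s_0\ge0$,
$$
\tfrac14\int_{|s|>s_0}F_x(s)\,ds\le e^{-s_0/2}. \tag{6}
$$
Part (a) follows from that lemma, from (6), and from $\cos\omega s\ge1/2$ for $|s|\le2\Lambda/3$.

For (b), let $\phi(s)=\cos\omega s$ on $[-\Lambda,\Lambda]$ and $\phi(s)=0$ elsewhere. We claim that for all $s$ and $u$,
$$
\tfrac12\big(\phi(s+u)+\phi(s-u)\big)\ge(1-\omega^2u^2/2)\,\phi(s).
$$
If $|s|>\Lambda$ or $|u|>2\Lambda$, the right side is at most 0. Otherwise the left side is at least $\cos\omega s\cos\omega u$, because $\phi(v)\ge\cos\omega v$ for $|v|\le3\Lambda$. This proves the claim, and so $\mathbb E\phi(s+Z)\ge(1-\vartheta/2)\phi(s)$. It remains to note that
$$
\Psi_\Lambda(c\circledast x)=\tfrac14B(c)\int F_x(s)\,\mathbb E\phi(s+Z)\,ds .
$$

For (c), let $G(x)=\frac14\int_{\mathbb R}F_x(s)\cos(\omega s)\,ds$. By (6), $|G-\Psi_\Lambda|\le e^{-\Lambda/2}$ on all channels. By Lemma IV.1(b) and the symmetry of $Z$,
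$$
G(c\circledast x)=B(c)\,\mathbb E\cos(\omega Z)\,G(x).
$$
Finally, $\mathbb E\cos\omega Z=1-\vartheta/2+o(\omega^2)$ lies in $[0,1-\vartheta/3]$ for large $\Lambda$. ∎

The next proposition is the main step, and it holds for both ensembles. In it and below, $\Lambda_0$ is a large constant that depends only on $c$, and
$$
R>0,\qquad \Lambda\ge\Lambda_0+12\ln D,\qquad P\le e^{-9\Lambda}. \tag{7}
$$
Thus $1\le D\le e^{\Lambda/12}$. Since $\vartheta$ is of order $\Lambda^{-2}$, a quantity that is exponentially small in $\Lambda$ is negligible compared with a fixed power of $\vartheta$. We take $\Lambda_0$ large enough for the finitely many such comparisons made below.

**Proposition IV.3.** *Assume (7). Let $M=3D$ for $\mathscr L(L,\Gamma)$ and $M=7D^2$ for $\mathscr G(L,A)$, and put*
$$
\eta=\frac{\vartheta^2}{5400M}.
$$
*Then either $y_t-y_{t+1}\ge\eta$ for some $t$, or $y_t\ge\eta$ for all $t$.*

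*Proof.* Let $j$ be the number in Lemma III.1 for a uniformly chosen edge. Call the edge *light* if $j\le le^{\Lambda/2}$. Since $\mathbb Ej\le Dl$, at most a proportion $De^{-\Lambda/2}$ of the edges are not light. Put
$$
\bar\jmath=\mathbb E[\,j\,\mathbf 1_{\text{light}}\,]\le Dl,\qquad g=\bar\jmath\,\lambda_2B(c).
$$

*Step 1. We show that $g\le1+\vartheta/6$.* We may assume $g\ge1$, so that $L_2\ge1/(2D)$. By (5) and (7), $y_t\le e^{-2\Lambda}$ for some $t$. Fix such a $t$. For $|s|\le2\Lambda$ and a light edge, Lemma IV.1(a) and (4) give
$$
jE_{a_{t+1}}(s)\le le^{\Lambda/2}\,e^{\Lambda}B(a_{t+1})\le2e^{-\Lambda/2}.
$$
Apply Lemma III.1, the lower bound in Lemma IV.1(c), and the inequality $1-(1-E)^j\ge jE(1-jE/2)$. On $[-2\Lambda,2\Lambda]$ we obtain
$$
F_{b_{t+1}}\ge(1-e^{-\Lambda/2})\,\bar\jmath\,F_{a_{t+1}}\ge(1-e^{-\Lambda/2})\,\bar\jmath\,\lambda_2F_{c\circledast b_t}.
$$
Lemma IV.2(b), with $2\Lambda$ in place of $\Lambda$, now yields
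$$
\Psi_{2\Lambda}(b_t)\ge\Psi_{2\Lambda}(b_{t+1})\ge(1-e^{-\Lambda/2})(1-\vartheta/8)\,g\,\Psi_{2\Lambda}(b_t).
$$
Since $\bar\jmath>0$ and $B(c)>0$, induction shows that no $b_t$ is perfect. Hence $\Psi_{2\Lambda}(b_t)>0$, and the claim follows on dividing by it.

*Step 2. We estimate one iteration.* Write $\Psi=\Psi_\Lambda$, and let $t$ be any index with $y_t\le1/2$. By Lemma III.1 and the upper bound in Lemma IV.1(c),
$$
\Psi(b_{t+1})\le\bar\jmath\,\Psi(a_{t+1})+De^{-\Lambda/2}+\mathbb E B(z).
$$
The last term is 0 for $\mathscr L(L,\Gamma)$. For $\mathscr G(L,A)$ we have $n=Dl$, and by (4) it is at most $4D^2y_t^2$. As in (4),
$$
\Psi(a_{t+1})\le\lambda_2\Psi(c\circledast b_t)+3y_t^2/l .
$$
Combine these bounds with Lemma IV.2(c), Step 1, and $\bar\jmath\lambda_2\le2D$. We get
$$
\Psi(b_{t+1})\le(1-\vartheta/6)\,\Psi(b_t)+My_t^2+5De^{-\Lambda/2}. \tag{8}
$$

*Step 3. We find a large step.* Put $\psi=\vartheta/(216M)$, so that $\eta=\vartheta\psi/25\le\psi/2$. If $\Psi(b_t)>\psi$ for all $t$, then $y_t\ge\eta$ for all $t$.

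Otherwise let $t$ be the first index with $\Psi(b_t)\le\psi$. Since $y_0=1$, Lemma IV.2(a) shows that $t\ge1$. If $\Psi(b_t)<\psi/2$, the same lemma gives $y_{t-1}-y_t\ge\psi/2\ge\eta$.

In the remaining case $\psi/2\le\Psi(b_t)\le\psi$, and $y_t\le2\psi+e^{-\Lambda/3}\le3\psi$. By (8),
$$
y_t-y_{t+1}\ge\Psi(b_t)-\Psi(b_{t+1})\ge\frac{\vartheta\psi}{12}-9M\psi^2-5De^{-\Lambda/2}
=\frac{\vartheta\psi}{24}-5De^{-\Lambda/2}.
$$
The right side is at least $\eta$, because $MDe^{-\Lambda/2}\le7e^{-\Lambda/4}$ is negligible compared with $\vartheta^2$. ∎

We can now prove the main result of the paper.

**Theorem IV.4.** *Let $c$ be a BMS channel of capacity $C$ that is not a BEC. There is $\kappa=\kappa(c)>0$ such that every ensemble $\mathscr L(L,\Gamma)$ with residual error rate $P\le\kappa K^{-108}$, in particular with $P=0$, satisfies*
$$
R\le C-\frac{\kappa}{K^3\ln^9(2K)} .
$$

*Remark.* The assumption on $c$ is necessary, since the sequences of [6] have $K=1$. For bounded $K$, the theorem also excludes sequences in which the residual error rate merely tends to zero.

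*Proof.* We may assume $R>0$. For small $\kappa$, the inequality $\varepsilon^*\ge0$ gives $1-R\ge(1-C)/2$. By (1), $D\le2K/(1-C)$. Take $\Lambda=\Lambda_0+12\ln D$. Then (7) holds if $\kappa$ is small enough.

*Step 1.* Let $a\succeq a'$ and $\delta=\rho[a]-\rho[a']$. We claim that
$$
\mathcal C(a,a')\ge\frac{\langle\delta,\delta\rangle}{2D}. \tag{9}
$$
For single-parity-check codes, $\mu_m(\rho[a])=f(\mu_m(a))$, where $f(u)=\mathbb E[1-(1-u)^{n-1}]$ and the average is over edges. The function $f$ is nondecreasing, with $f'\le Dl$.

Put $u=\mu_m(a)$ and $u'=\mu_m(a')$. For $u'\le v\le u$ we have $f(u)-f(v)\ge\max\{0,\mu_m(\delta)-Dl(v-u')\}$, and $u-u'\ge\mu_m(\delta)/(Dl)$. Hence the $m$th term of $\mathcal C(a,a')$ is
$$
l\gamma_m\int_{u'}^u\big(f(u)-f(v)\big)\,dv\ \ge\ \frac{\gamma_m\mu_m(\delta)^2}{2D}.
$$
Summing over $m$ proves (9).

*Step 2.* We show that $B(\delta)\ge\eta$ implies
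$$
\langle\delta,\delta\rangle\ge\frac{\eta^2}{4\ln(4/\eta)} . \tag{10}
$$
The binomial series for the square root gives $B=\sum_m\alpha_m\mu_m$, with $\alpha_m=\binom{2m}m4^{-m}/(2m-1)$. Since $\binom{2m}m4^{-m}\le(\pi m)^{-1/2}$,
$$
\frac{\alpha_m^2}{\gamma_m}\le\frac1{2m},\qquad
\sum_{m>k}\alpha_m=\binom{2k}k4^{-k}\le k^{-1/2}.
$$
Take $k=\lceil4/\eta^2\rceil$. The terms with $m>k$ contribute at most $\eta/2$ to $B(\delta)$. The Cauchy–Schwarz inequality for the other terms gives $\eta^2/4\le\frac12(1+\ln k)\langle\delta,\delta\rangle$. Since $1+\ln k\le2\ln(4/\eta)$, this proves (10).

*Step 3.* Apply (9) and (10) to $(a_t,a_{t+1})$ in the first alternative of Proposition IV.3, and to all pairs $(a_t,\Delta_\infty)$ in the second. In either case Lemma III.2 gives
$$
C-R+h(P)\ge\frac{\eta^2}{8D\ln(4/\eta)}\ge\frac{\kappa_1}{D^3\Lambda^9},
$$
where $\kappa_1>0$ depends only on $\sigma$. The term $h(P)\le e^{-8\Lambda}$ is at most half of the right side. Since $D=O(K)$ and $\Lambda=O(\ln(2K))$, the theorem follows. ∎

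**Example 1.** If the checks have one weight or two consecutive weights, then $K\le2$. For the BSC, $Z=\pm\ln\frac{1-p}p$, and for the Gaussian channel $Z$ is a centered normal variable. In both families the constants above are uniform on compact ranges of the noise parameter.

Hence for every $R\in(0,1)$ there is $\delta(R)>0$ such that no ensemble of this kind and of rate $R$ corrects a proportion
$$
h^{-1}(1-R)-\delta(R)
$$
of random errors, however large the degrees are. Likewise, the thresholds obtained by continuing the optimization of [8] do not converge to the Shannon limit. The constant given by our proof is very small, so there is no conflict with the values computed there.

The next consequence needs no assumption on the degree distributions.

**Corollary IV.5.** *Let $c$ not be a BEC. There is $\kappa'=\kappa'(c)>0$ such that every ensemble $\mathscr L(L,\Gamma)$ with $P=0$ and rate $R=C-\varepsilon>0$ satisfies*
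$$
\frac{n_{\max}}{\bar n}\ \ge\ K\ \ge\ \frac{\kappa'}{\varepsilon^{1/3}\ln^3(2/\varepsilon)},
\qquad
L_2\le\frac{\varepsilon^{1/3}\ln^3(2/\varepsilon)}{\kappa'},
$$
*where $n_{\max}$ and $\bar n$ are the largest and the average check weight.*

*Proof.* The first inequality follows from the definition of $K$. The second is immediate if $K>1/\varepsilon$, and otherwise follows from Theorem IV.4.

Since $P=0$, we may let $\Lambda\to\infty$ in Step 1 of Proposition IV.3. This recovers the stability condition $(Dl-1)\lambda_2B(c)\le1$ of [7]. As $Dl\ge2$ and $K\le D$, we get $KL_2B(c)\le1$, which gives the bound on $L_2$. ∎

## V. Achievable rates for the ensemble $\mathscr G(L,A)$

Inequality (9) is specific to single-parity-check codes. For a general local code we use the term $\mathcal V$ of Lemma III.2 as well, together with the following estimate.

**Lemma V.1.** *If $b\succeq b'$ and $\delta=b-b'$, then*
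$$
\mu_1(\delta)\ge B(\delta)^4/8,\qquad \mu_1(c\circledast\delta)\ge\kappa_2\,\mu_1(\delta),
$$
*where $\kappa_2=\int e^{-3|\ell|/2}\,\tilde c(d\ell)>0$.*

*Proof.* Checking on BSCs shows that $\mu_1(x)=\int\operatorname{sech}(\ell/2)\,\tilde x(d\ell)$. The kernel $e^{-|s|/2}$ inverts the operator $\frac14-\frac{d^2}{ds^2}$, which maps $\operatorname{sech}(s/2)$ to $w(s)=\frac12\operatorname{sech}^3(s/2)$. Therefore $\mu_1(x)=\int F_xw$.

Let $f=F_b-F_{b'}\ge0$. The second claim follows from Lemma IV.1(b) and the inequality $w(s+\ell)\ge e^{-3|\ell|/2}w(s)$.

For the first claim, assume $B(\delta)>0$ and choose $s_0$ with $e^{-s_0/2}=B(\delta)/2$. By (6), the integral of $f$ over $[-s_0,s_0]$ is at least $2B(\delta)$. On that interval $w\ge B(\delta)^3/16$. ∎

**Theorem V.2.** *Let $c$ be a BMS channel that is not a BEC. There is $\kappa=\kappa(c)>0$ with the following property. If $A$ has $r$ parity checks and any length, and $\mathscr G(L,A)$ has residual error rate $P\le\kappa r^{-108}$, then*
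$$
R\le C-\kappa r^{-48}.
$$

*Proof.* As before, we may assume that $D\le2r/(1-C)$ and that (7) holds with $\Lambda=\Lambda_0+12\ln D$. Since $h(P)\le e^{-8\Lambda}$, it suffices to prove $\varepsilon^*\ge e^{-4\Lambda}$.

*Case 1: $L_2\ge e^{-2\Lambda}$.* The number $\eta$ of Proposition IV.3 is at least $e^{-\Lambda/5}$, while (5) gives $\lim y_t\le e^{-\Lambda}$. Hence some $\delta=b_t-b_{t+1}$ has $B(\delta)\ge\eta$.

Every degree contributes nonnegatively to $\mathcal V(b_t,b_{t+1})$. Keeping only degree two and the term $m=1$, and using Lemma V.1, we obtain
$$
\varepsilon^*\ge L_2\gamma_1\,\mu_1(c\circledast\delta)\,\mu_1(\delta)\ge L_2\gamma_1\kappa_2\,\eta^8/64\ge e^{-4\Lambda}.
$$

*Case 2: $L_2<e^{-2\Lambda}$.* Suppose that $\varepsilon^*<e^{-4\Lambda}$. Put $u_t=\mu_1(b_t)$ and $v_t=l\mu_1(a_t)$. We show that the area inequality forces $u_t$ to decrease more slowly than the decoder actually makes it decrease.

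By the last claim of Lemma III.1 and Lemma IV.1(c), every channel $a$ satisfies
$$
\mu_1(\rho[a])\le Dl\,\mu_1(a),\qquad B(\rho[a])\le Dl\,B(a). \tag{11}
$$
Let $a_t\succeq a'$ and $v'=l\mu_1(a')$. Keep only the term $m=1$ of $\mathcal C$. Since $u_t\le Dv_t$,
$$
\mathcal C(a_t,a')\ge\gamma_1\int_{v'}^{v_t}(u_t-Dv)_+\,dv=\frac{\gamma_1}{2D}(u_t-Dv')_+^2 .
$$
Put $\xi=(2D\varepsilon^*/\gamma_1)^{1/2}\le\frac12e^{-3\Lambda/2}$. Lemma III.2 gives
$$
u_t\le Dv_{t+1}+\xi,\qquad\lim_t u_t\le\xi . \tag{12}
$$

We claim that
$$
u_t\ge e^{-3\Lambda/2}\quad\Longrightarrow\quad u_{t+1}\ge\frac{u_t}{24D}. \tag{13}
$$
Indeed, (12) gives $v_{t+1}\ge u_t/(2D)$. Let $b$ be a channel on the segment from $b_t$ to $b_{t+1}$ with $\mu_1(b)\le u_t/(12D)$. By (3) and (4),
$$
l\mu_1(\lambda[b])\le L_2+3\mu_1(b)\le\frac{3u_t}{8D}\le v_{t+1}-\frac{u_t}{8D}.
$$
If (13) fails, then $\mu_1(b)$ sweeps the whole interval $[u_t/(24D),\,u_t/(12D)]$ along the segment. The term $m=1$ then gives
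$$
\mathcal V(b_t,b_{t+1})\ge\gamma_1\cdot\frac{u_t}{24D}\cdot\frac{u_t}{8D}>e^{-4\Lambda},
$$
contrary to Lemma III.2. This proves (13).

Since $u_0=1$, by (12) there is a first index $t\ge1$ with $u_t\le e^{-\Lambda}$. Applying (13) at $t-1$, $t$ and $t+1$ gives
$$
u_{t+2}\ge e^{-\Lambda}(24D)^{-3}\ge24^{-3}e^{-5\Lambda/4}.
$$
On the other hand, (4) and (11) give $y_{k+1}\le D(L_2+3y_k^2)$ whenever $y_k\le1/2$. By (3), $y_t^2\le e^{-\Lambda}$. Hence $y_{t+1}\le4De^{-\Lambda}$ and
$$
u_{t+2}\le y_{t+2}\le49D^3e^{-2\Lambda}\le49e^{-7\Lambda/4}.
$$
The two bounds on $u_{t+2}$ are incompatible for large $\Lambda$. ∎

**Example 2.** A Hamming code of length $n$ has $r=\log_2(n+1)$, and a BCH code correcting a fixed number of errors has $r=O(\log n)$. With such local codes, a gap $\varepsilon$ is impossible unless $n\ge\exp(\Omega(\varepsilon^{-1/48}))$, whatever the degrees of the coordinates.

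We have not optimized the exponent in Theorem V.2, but its polynomial form cannot be improved. The construction below uses component codes of graded rates, in the manner of irregular product codes [21].

**Proposition V.3.** *For every BMS channel with $0<C<1$ and every large $m$, there is a local code $A$ with $r\le m^5$ such that the ensemble $\mathscr G(L,A)$ with $L_2=1$ has $R\ge C-4/m$ and $P\le e^{-m}$.*

*Proof.* Put $n_0=m^4$ and $c_k=\frac kmc+(1-\frac km)\Delta_\infty$ for $1\le k\le m$. Take a uniformly random parity-check matrix with $n_0$ columns and $r_k=\lceil n_0(H(c_k)+1/m)\rceil$ rows.

For one use of any BMS channel, $-\log_2\Pr(X|Y)$ is nonnegative and exceeds $s$ with probability at most $2^{1-s}$. Fix a coordinate $i$. By Bernstein's inequality, except with probability $e^{-\Omega(m^2)}$, the outputs $Y_{\sim i}$ of $c_k$ place the input in a list of at most $2^{1+n_0(H(c_k)+1/(2m))}$ words. The syndrome identifies it in the list except with probability $2^{1-n_0/(2m)}$.

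With probability tending to one, the matrix has full rank and satisfies the assumptions of Section II. So there is such a code $A_k$ whose extrinsic error probability on $c_k$, averaged over the coordinates, is at most $\beta=e^{-\Omega(m^2)}$. Let $A=A_1\oplus\dots\oplus A_m$. Then $r\le m^5$ and
$$
1-R=2m^{-5}\sum_k r_k\le1-C+4/m .
$$

Put $e_0=0$ and $e_{t+1}=n_0e_t+\beta$. We claim that after $t\le m$ iterations, the messages leaving each $A_k$ with $k>m-t$ have error probability at most $e_t$. If this holds for some $t<m$, then $a_{t+1}$ is at least as good as the mixture of a BSC with parameter $e_t$, with weight $t/m$, and $c$, with weight $1-t/m$. This mixture can be coupled with $c_{m-t}$ so that each output differs with probability at most $e_t$. The messages leaving $A_{m-t}$ therefore have error probability at most $e_{t+1}$, and the other messages do not get worse. Thus $P\le e_m\le mn_0^m\beta\le e^{-m}$. ∎

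## VI. Conclusion

We have shown that the erasure channel is exceptional for iterative decoding of codes on random graphs. On every other BMS channel, LDPC ensembles whose check weights have bounded relative variance stay a constant distance from capacity. So do ensembles with a fixed positive proportion of coordinates of degree two, and generalized LDPC ensembles whose local code has a bounded number of parity checks.

The results concern the design rate and the usual order of limits, in which the length grows before the number of iterations. For LDPC ensembles with unbounded $K$ we give a necessary rate of growth and no construction, and we do not know whether the exponent $1/3$ is optimal. It would also be interesting to find the actual value of the gap for checks of a single weight.
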